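\documentclass[a4paper,11pt]{amsart}

\usepackage{amssymb}
\usepackage[pdfborder={0 0 0}]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{setup}[thm]{Setup}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tors}{tors}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\tr}{tr}
\newcommand{\ifsv}[1]{\left\bracevert\!#1\!\right\bracevert}
\newcommand{\ucov}[1]{\widetilde{#1}}

\title{Simplicial volume and homotopy circle actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

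\begin{document}

\begin{abstract}
Circle actions force the simplicial volume of a closed manifold to vanish. We
show that, if the orbits are $\pi_1$-injective, an action up to coherent homotopy
is enough, even for the integral foliated simplicial volume. There is no
assumption on the higher homotopy groups of the manifold or on the dimension of
the homotopy orbit space. The main step is a localisation theorem: The Euler
class of such an action is nilpotent over the bounded integer-valued functions on
every free probability measure preserving action. The proof combines random
Voronoi decompositions, the measurable Lov\'asz local lemma and the parametrised
uniform boundary condition.
\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Gromov and Yano, an oriented closed connected manifold with a
non-trivial smooth $S^1$-action has simplicial volume
zero~\cite{vbc,yano}. For $\pi_1$-injective orbits, Fauser obtained the same
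conclusion for the integral foliated simplicial volume~\cite{fauser}, and
Campagnolo and Corro extended this to foliations by circles~\cite{cc}. These
invariants depend only on the homotopy type of the manifold. The proofs, however,
need an orbit space of smaller dimension. One may therefore ask whether the
vanishing is a fact of homotopy theory. We show that, for $\pi_1$-injective
orbits, it is.

A \emph{homotopy $S^1$-action} on a connected space~$M$ is a principal
$S^1$-bundle $P\longrightarrow B$ over a CW-complex, together with a homotopy
equivalence~$P\simeq M$. The base~$B$ may have infinite dimension. The action is
\emph{$\pi_1$-injective} if the fibre has infinite order in~$\pi_1(M)$. Every
continuous action gives rise to a homotopy action through the Borel construction.

\begin{thm}[vanishing for homotopy $S^1$-actions]\label{thm:main}
Let $M$ be an oriented closed connected manifold with a $\pi_1$-injective
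homotopy $S^1$-action. Then
\[ \|M\| = \ifsv{M} = 0. \]

In fact, $\ifsv{M}^\alpha=0$ holds for every essentially free standard
$\pi_1(M)$-space~$\alpha$.
\end{thm}

The following theorem replaces the dimension bound on the orbit space. For
smooth actions, its rational part is the classical fact that the Euler class of
an action without fixed points is nilpotent.

\begin{thm}[localisation]\label{thm:loc}
Let $M$ be homotopy equivalent to a finite connected CW-complex, and let
$P\longrightarrow B$ be a $\pi_1$-injective homotopy $S^1$-action on~$M$ with
Euler class~$e\in H^2(B;\Z)$. Then there is a~$k\in\N$ such that
\[ e^k = 0 \quad\text{in } H^{2k}\bigl(B;L^\infty(X;\Z)\bigr) \]
for every essentially free standard $\pi_1(B)$-space~$X$. In particular,
$e^k=0$ in~$H^{2k}(B;\Q)$.
\end{thm}

Vanishing of the simplicial volume is known for fibre bundles with amenable
fibre~\cite{vbc} and for more general fibrations~\cite{lm}, under bounds on the
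size of the base that are not available here. Nor can one reduce to genuine
actions: For aspherical~$M$, a $\pi_1$-injective homotopy action exists exactly
if $\pi_1(M)$ has non-trivial centre, and such manifolds need not admit a circle
action~\cite{cwy}. This special case of Theorem~\ref{thm:main} is also a case of
L\"uck's question on amenable normal subgroups~\cite[Question~14.39]{lueck},
which has been studied under additional hypotheses on the quotient
group~\cite{bcl,cm}. We do not settle L\"uck's question for general amenable
normal subgroups. Our concern is the circle, on manifolds with arbitrary higher
homotopy groups.

The proof of Theorem~\ref{thm:loc} builds on the sparse-chain vanishing theorem
from OpenAI's proof of the Bass trace conjecture~\cite[Section~2]{openai}. That
theorem says that invariant complex cocycles of high degree vanish on cycles
whose simplices are connected subsets of a fixed graph of bounded degree. We take
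from it the key comparison between the volume~$1/d!$ of such a $d$-simplex and
the size~$\sqrt d$ of the gradients of distance functions. Its proof uses
separating filtrations and a limiting argument. We need an exact statement over
the integers (Theorem~\ref{thm:paths}), which we obtain from the exponentially
shifted Voronoi decompositions of Miller, Peng and Xu~\cite{mpx} and from
Bernshteyn's measurable local lemma~\cite{bernshteyn}. To pass from
Theorem~\ref{thm:loc} to Theorem~\ref{thm:main}, we use Fauser's technique of
inductive fillings~\cite{fauser}, which rests on the parametrised uniform
boundary condition of Fauser and L\"oh~\cite{ubc}.

\subsection*{Applications}

Rationally, homotopy actions behave like free actions. For smooth actions, the
second item below is due to Browder and Hsiang~\cite{bh}.

\begin{cor}[rational structure]\label{cor:rational}
Let $M$ be an oriented closed connected $n$-manifold with a $\pi_1$-injective
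homotopy $S^1$-action $P\longrightarrow B$, and let $z\in\pi_1(M)$ be the class
of the fibre.
\begin{enumerate}
\item We have $H_j(B;\Q)=0$ for all~$j\geq n$.
\item The image of~$[M]$ in $H_n(\pi_1(M)/\langle z\rangle;\Q)$ is zero.
\item There are an oriented closed connected smooth $n$-manifold~$N$ with a free
$S^1$-action with $\pi_1$-injective orbits and a map~$N\longrightarrow M$ of
non-zero degree.
\end{enumerate}
\end{cor}

The integral statement gives information on finite coverings. We
write~$\|\cdot\|_\Z$ for the minimal $\ell^1$-norm of integral fundamental
cycles. A descending chain of finite index subgroups is a \emph{Farber chain} if
the action on its coset tree is essentially free; this holds for chains of normal
subgroups with trivial intersection.

\begin{cor}[finite coverings]\label{cor:covers}
Let $M$ be as in Theorem~\ref{thm:main}, let $(\Gamma_i)_{i\in\N}$ be a Farber
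chain in~$\Gamma=\pi_1(M)$, and let $M_i$ be the corresponding coverings of~$M$.
Then, for all~$j\in\N$ and all principal ideal domains~$R$, the sequences
\[ \frac{\|M_i\|_\Z}{[\Gamma:\Gamma_i]},\qquad
   \frac{\rk_R H_j(M_i;R)}{[\Gamma:\Gamma_i]},\qquad
   \frac{\log|\tors H_j(M_i;\Z)|}{[\Gamma:\Gamma_i]}
\]
converge to zero. In particular, if $\Gamma$ is residually finite, then the
stable integral simplicial volume of~$M$ is zero.
\end{cor}

\begin{proof}
Let $\alpha$ be the action on the coset tree. The first sequence converges
to~$\ifsv{M}^\alpha$, and the upper limits of the other two are bounded by
multiples of~$\ifsv{M}^\alpha$~\cite[Theorems~2.6 and~1.6]{flps}. Now apply
Theorem~\ref{thm:main}.
\end{proof}

\subsection*{Organisation of this article}

Section~\ref{sec:borel} provides a periodic model for the chain complex of the
homotopy orbit space. Section~\ref{sec:ifsv} collects what we need on integral
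foliated simplicial volume. In Section~\ref{sec:paths} we show that cocycles of
high degree become parametrised coboundaries on paths. Small cycles in circle
bundles are constructed in Section~\ref{sec:small}, and Section~\ref{sec:proof}
contains the proofs of the results stated above.

\section{The homotopy orbit space}\label{sec:borel}

\begin{setup}\label{setup}
Let $M$ be homotopy equivalent to a finite connected CW-complex; closed connected
manifolds have this property~\cite{west}. Let $p\colon P\longrightarrow B$ be a
$\pi_1$-injective homotopy $S^1$-action on~$M$ with Euler class~$e$. Pulling back
along a homotopy equivalence, we may assume that $B$ is an ordered simplicial
complex. We identify $\Gamma:=\pi_1(M)$ with~$\pi_1(P)$. The class~$z$ of the
fibre is central in~$\Gamma$, and we put
\[ \Lambda:=\langle z\rangle\cong\Z,\qquad G:=\Gamma/\Lambda\cong\pi_1(B),\qquad
   P_j:=p^{-1}(B^{(j)}).
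\]
The group~$G$ is finitely generated.
\end{setup}

For every $\Z G$-module~$L$ there is a Gysin sequence, natural in the bundle:
\begin{equation}\label{eq:gysin}
 H_{j+2}(B;L)\xrightarrow{\ \cap e\ } H_j(B;L)\xrightarrow{\ \tr\ }
 H_{j+1}(P;L)\xrightarrow{\ p_*\ } H_{j+1}(B;L).
\end{equation}

\begin{lem}\label{lem:euler}
The class~$e$ is the pullback of a class~$e_G\in H^2(G;\Z)$ along the classifying
map of~$B$.
\end{lem}

\begin{proof}
The connecting map $\pi_2(B)\longrightarrow\pi_1(S^1)$ is zero because the fibre
is $\pi_1$-injective. Up to sign, this map is evaluation of~$e$. Hence $e$ pulls
back to zero on the universal covering~$\ucov B$, and the claim follows from the
exact sequence $H^2(G;\Z)\to H^2(B;\Z)\to H^2(\ucov B;\Z)$.
\end{proof}

The next construction is a variant of Wall's resolutions for group
extensions~\cite{wall}. What matters for us is that one finite set~$S$ works in
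all degrees.

\begin{prop}[periodic model]\label{prop:model}
There are a non-negatively graded complex~$D'$ of finitely generated based free
$\Z G$-modules, a chain homotopy equivalence
$\varphi\colon D'\longrightarrow D:=C_*(\ucov B;\Z)$, and a finite
set~$S\subset G$ such that all matrix entries of all differentials of~$D'$ are
supported in~$S$.
\end{prop}

\begin{proof}
Let $W\longrightarrow B$ be the disc bundle with boundary~$P$, and let
$\overline W$ and~$\overline P$ be the pullbacks to~$\ucov B$. The sequence
\[ 0\longrightarrow C_*(\overline P)\longrightarrow C_*(\overline W)
   \longrightarrow C_*(\overline W,\overline P)\longrightarrow 0
\]
of free $\Z G$-complexes splits in each degree. The first term is homotopy
equivalent to a finite based free complex~$C$, say with $C_m=0$ for~$m>m_0$,
because $P\simeq M$. The second term is homotopy equivalent to~$D$. By the Thom
isomorphism, the third is homotopy equivalent to~$D$ shifted up by two degrees.
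Mapping cones are homotopy invariant. Hence there are $\Z G$-linear maps
$\tau\colon D_m\longrightarrow C_{m+1}$ with $\partial\tau+\tau\partial=0$ and a
homotopy equivalence $\psi\colon E\longrightarrow D$, where
\[ E_m:=C_m\oplus D_{m-2},\qquad
   \partial(c,x):=(\partial c+\tau x,\partial x).
\]
Put $D'_m:=0$ for~$m<0$ and define recursively
\begin{align*}
 D'_m&:=C_m\oplus D'_{m-2},\\
 \partial'(c,x)&:=(\partial c+\tau\varphi x,\ \partial' x),\\
 \varphi(c,x)&:=\psi(c,\varphi x).
\end{align*}
By induction on the degree,
\begin{align*}
 \partial'\partial'(c,x)&=(\partial\tau\varphi x+\tau\partial\varphi x,\ 0)=0,\\
 \varphi\partial'(c,x)&=\psi(\partial c+\tau\varphi x,\ \partial\varphi x)
   =\partial\varphi(c,x).
\end{align*}
So $\varphi$ is a chain map. It is the composition of
$\id\oplus\varphi\colon D'\longrightarrow E$ with the equivalence~$\psi$, and
$\id\oplus\varphi$ is the identity on the common subcomplex~$C$. Therefore
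$H_m(\Cone\varphi)\cong H_{m-2}(\Cone\varphi)$ for all~$m$. These groups vanish
in negative degrees, and thus in all degrees. As both complexes are free and
bounded below, $\varphi$ is a homotopy equivalence.

We give~$D'$ the basis induced by that of~$C$. By the recursion, every non-zero
matrix entry of~$\partial'$ is an entry of the differential of~$C$ or of one of
the maps $\tau\varphi\colon D'_m\longrightarrow C_{m+1}$ with~$m<m_0$. These are
finitely many finite matrices.
\end{proof}

We enlarge~$S$ to a finite symmetric generating set of~$G$ that contains~$1$, and
write~$\dist$ for the left-invariant word metric. Let $C_m(G):=\Z[G^{m+1}]$ be
the homogeneous bar resolution. For~$g\in G$, the cone operator
$g*(g_0,\dots,g_m):=(g,g_0,\dots,g_m)$ is a contraction of the augmented complex.

\begin{defi}[path]
A \emph{path of length~$m$} is a tuple $(g_0,\dots,g_m)\in G^{m+1}$ with
$\dist(g_{i-1},g_i)\leq1$ for all~$i\in\{1,\dots,m\}$.
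\end{defi}

\begin{cor}\label{cor:theta}
There is an augmentation-preserving $\Z G$-chain map
$\theta\colon D'\longrightarrow C_*(G)$ whose values are linear combinations of
paths.
\end{cor}

\begin{proof}
Let $\varepsilon\colon D'_0\longrightarrow\Z$ be the augmentation induced
by~$\varphi$. On basis elements~$b$ we put $\theta(b):=\varepsilon(b)\cdot(1)$ in
degree~$0$ and $\theta(b):=1*\theta(\partial'b)$ in positive degrees. This
defines a chain map. Inductively, $\theta(b)$ is a combination of paths starting
at~$1$: The chain~$\partial'b$ is a combination of elements~$gb'$ with $g\in S$
and $b'$ in the basis, and $\theta(gb')$ consists of paths starting at~$g$.
\end{proof}

\section{Parametrised chains and the uniform boundary condition}\label{sec:ifsv}

\subsection{Integral foliated simplicial volume}

A \emph{standard $\Gamma$-space} $\alpha=\Gamma\curvearrowright(Y,\mu)$ is a
measure preserving action of a countable group~$\Gamma$ on a standard Borel
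probability space. The ring~$L^\infty(Y;\Z)$ is a right $\Z\Gamma$-module via
$(f\gamma)(y)=f(\gamma y)$; for cohomology we use the corresponding left module.
If $P$ has fundamental group~$\Gamma$, we put
\[ C_*(P;\alpha):=L^\infty(Y;\Z)\otimes_{\Z\Gamma}C_*(\ucov P;\Z). \]
For singular simplices~$\sigma_i$ in pairwise distinct $\Gamma$-orbits, the
\emph{parametrised $\ell^1$-norm} is given by
\[ \Bigl|\sum_i f_i\otimes\sigma_i\Bigr|_1:=\sum_i\int_Y|f_i|\,d\mu. \]
It induces a semi-norm on homology, which is preserved by homotopy equivalences.

\begin{defi}[integral foliated simplicial volume~\cite{schmidt}]
Let $M$ be an oriented closed connected $n$-manifold and let $\alpha$ be a
standard $\pi_1(M)$-space. We write $[M]^\alpha\in H_n(M;\alpha)$ for the image
of the fundamental class under the inclusion of the constant functions, and
$\ifsv{M}^\alpha$ for its semi-norm. The \emph{integral foliated simplicial
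volume}~$\ifsv{M}$ is the infimum of these numbers over all~$\alpha$.
\end{defi}

Integrating the coefficients shows that $\|M\|\leq\ifsv{M}$.

\subsection{The circle}

\begin{thm}[parametrised chains on~$S^1$]\label{thm:ubc}
Let $\alpha=\Lambda\curvearrowright Y$ be an essentially free standard space of
the group~$\Lambda=\pi_1(S^1)$.
\begin{enumerate}
\item We have $\ifsv{S^1}^\alpha=0$~\cite[Theorem~1.9]{flps}.
\item The complex~$C_*(S^1;\alpha)$ satisfies the \emph{uniform boundary
condition}: For each~$j$ there is a constant~$c_j$ such that every null-homologous
$j$-cycle~$x$ bounds a chain of norm at
most~$c_j\cdot|x|_1$~\cite[Theorem~1.3]{ubc}.
\end{enumerate}
\end{thm}

The second statement carries over to~$\Delta^m\times S^1$, with different
constants: Project to~$S^1$, fill there, and add the prism of the deformation
retraction, which is a bounded operator. Moreover,
\begin{equation}\label{eq:circle}
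 H_1(\Delta^m\times S^1;\alpha)\cong L^\infty(Y;\Z)^\Lambda,\qquad
 H_j(\Delta^m\times S^1;\alpha)=0\quad\text{for }j\geq2,
\end{equation}
where an invariant function~$a$ corresponds to $a$ times the class of the circle.

\subsection{Weak containment}

A standard $\Gamma$-space $\alpha=\Gamma\curvearrowright(Y,\mu)$ is \emph{weakly
contained} in $\alpha'=\Gamma\curvearrowright(Y',\mu')$, in
symbols~$\alpha\prec\alpha'$, if the following holds: For any finite
set~$F\subset\Gamma$ and measurable sets $A_1,\dots,A_l\subset Y$, the
numbers~$\mu(\gamma A_i\cap A_j)$ with~$\gamma\in F$ can be simultaneously
approximated by the corresponding numbers of measurable sets
$A'_1,\dots,A'_l\subset Y'$. This relation is transitive.

\begin{thm}\label{thm:wc}
Let $\Gamma$ be an infinite countable group.
\begin{enumerate}
\item Bernoulli shifts of~$\Gamma$ are weakly contained in every essentially free
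standard $\Gamma$-space~\cite{aw}.
\item If $\Gamma$ is the fundamental group of an oriented closed connected
manifold~$M$ and $\alpha\prec\alpha'$ are essentially free, then
$\ifsv{M}^{\alpha'}\leq\ifsv{M}^\alpha$~\cite[Theorem~1.5]{flps}.
\end{enumerate}
\end{thm}

We will use the following instance of the well-known principle that shifts with
amenable stabilisers are weakly contained in Bernoulli shifts.

\begin{lem}\label{lem:wc}
In Setup~\ref{setup}, let $\alpha_0$ be the diagonal shift action of~$\Gamma$
on~$[0,1]^G\times[0,1]^\Gamma$. Then $\alpha_0$ is essentially free and weakly
contained in every essentially free standard $\Gamma$-space.
\end{lem}

\begin{proof}
Freeness holds already on the second factor. By Theorem~\ref{thm:wc}, it suffices
to show that $\alpha_0$ is weakly contained in the Bernoulli shift given by
independent uniform labels $U_\gamma,V_\gamma,W_\gamma\in[0,1]$
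for~$\gamma\in\Gamma$. For~$m\in\N$ put $V^m_\gamma:=V_{\gamma z^j}$, where
$j\in\{-m,\dots,m\}$ minimises~$U_{\gamma z^j}$. The family~$(V^m,W)$ depends
equivariantly on the labels.

Let $F\subset\Gamma$ be finite. With probability tending to~$1$
as~$m\to\infty$, the function~$V^m$ is constant on the intersection of~$F$ with
each $\Lambda$-coset. Its values at representatives of distinct cosets are
independent, uniform, and independent of~$W$. So the law of~$(V^m,W)|_F$
converges in total variation to the corresponding marginal of~$\alpha_0$, where
we view~$[0,1]^G$ as the space of $\Lambda$-invariant functions on~$\Gamma$.
Since cylinder sets are dense in the measure algebra, the claim follows.
\end{proof}

\section{Cocycles on paths}\label{sec:paths}

In this section, $G$ is any group with a finite symmetric generating set~$S$
containing~$1$, and $s:=\max(|S|,2)$. Balls of radius~$r$ have at most~$s^r$
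elements. Let $\Sigma^d\subset C_*(G)$ be the subcomplex spanned by the paths of
length~$d$ and all their faces. Since vertices may be repeated, it contains all
shorter paths.

\begin{thm}[parametrised vanishing on paths]\label{thm:paths}
There is a~$d_0\in\N$, depending only on~$s$, with the following property: For
all~$d\geq d_0$ and all essentially free standard $G$-spaces~$X$, the map
\[ H^d(G;\Z)\longrightarrow
   H^d\bigl(\Hom_{\Z G}(\Sigma^d,L^\infty(X;\Z))\bigr)
\]
given by restriction and change of coefficients is zero.
\end{thm}

\subsection{Random Voronoi decompositions}

For a tuple $\sigma=(g_0,\dots,g_m)$ and~$v\in G$, we define an affine function
on the standard simplex by
\[ f_v^\sigma\colon\Delta^m\longrightarrow\R,\qquad
   t\longmapsto\sum_{i=0}^m t_i\cdot\dist(v,g_i).
\]
These functions are compatible with faces, and $f^{g\sigma}_{gv}=f^\sigma_v$.
Given weights $w\colon G\longrightarrow[0,d]$ and~$t\in\Delta^m$, let
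$N_w(\sigma,t)$ be the set of all~$v\in G$ that maximise $w(v)-f_v^\sigma(t)$.

If $\sigma$ is a path of length~$d$, then this quantity is at least~$-d$
for~$v=g_0$, and at most $2d-\dist(v,g_0)$ for all~$v$. Hence $N_w(\sigma,t)$ is
non-empty and lies in the ball of radius~$3d$ around~$g_0$, and it depends only
on the weights in this ball. We call~$w$ \emph{good} for~$\sigma$ if
\[ |N_w(\sigma,t)|\leq d\quad\text{for all }t\in\Delta^d. \]

\begin{lem}[ties are rare]\label{lem:ties}
Let $\sigma$ be a path of length~$d\geq1$, let $V\subset G$ be finite, and let
$(w(v))_{v\in V}$ be independent exponential random variables of rate~$\lambda$.
The probability that, for some~$t\in\Delta^d$, at least $d+1$ elements of~$V$
attain $\max_{v\in V}(w(v)-f_v^\sigma(t))$ is at most
\[ \frac{\lambda^d\cdot(d+1)^{(d+1)/2}}{d!}. \]
\end{lem}

\begin{proof}
The coordinates $y_j:=t_j+\dots+t_d$ identify~$\Delta^d$ with the set
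\[ \Omega:=\{y\in\R^d\mid 1\geq y_1\geq\dots\geq y_d\geq0\} \]
of volume~$1/d!$. In these coordinates, $f_v^\sigma$ becomes
\[ f_v(y)=\dist(v,g_0)+\sum_{j=1}^d
   y_j\cdot\bigl(\dist(v,g_j)-\dist(v,g_{j-1})\bigr).
\]
As $\sigma$ is a path, the coefficients of the~$y_j$ lie in~$[-1,1]$.
For~$T\subset V$ with $|T|=d+1$ we consider the affine map
\[ A_T\colon\R\times\R^d\longrightarrow\R^T,\qquad
   (a,y)\longmapsto\bigl(a+f_v(y)\bigr)_{v\in T}.
\]
By Hadamard's inequality, its Jacobian is at most $J:=(d+1)^{(d+1)/2}$ in
absolute value.

All elements of~$T$ attain the maximum at a common point if and only if there is
an $(a,y)\in\R\times\Omega$ with $w|_T=A_T(a,y)$ and $w(v)\leq a+f_v(y)$ for
all~$v\in V\setminus T$. If $A_T$ is singular, this event has probability zero.
Otherwise we change variables by~$A_T$. Let $\rho$ and~$F$ be the density and the
distribution function of the exponential law. Summing over~$T$, we bound the
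probability in question by $J\cdot\int_\Omega I(y)\,dy$, where
\[ I(y):=\sum_{|T|=d+1}\int_\R\ \prod_{v\in T}\rho\bigl(a+f_v(y)\bigr)
   \prod_{v\in V\setminus T}F\bigl(a+f_v(y)\bigr)\,da.
\]
Fix~$y$ and put $\xi_v:=w(v)-f_v(y)$. In each summand we single out one
element~$u\in T$ and apply the inequality $\rho\leq\lambda\cdot(1-F)$ to the
other $d$~elements. Summing over all choices of~$u$ gives
\[ (d+1)\cdot I(y)\leq\lambda^d\cdot\sum_{u\in V}
   \mathbb{P}\bigl(\text{exactly $d$ of the $\xi_v$ exceed $\xi_u$}\bigr).
\]
The~$\xi_v$ are almost surely pairwise distinct, so the events on the right are
almost surely disjoint. Therefore $I(y)\leq\lambda^d$, which proves the lemma.
\end{proof}

\subsection{Removing all ties}

We use Bernshteyn's measurable version of the symmetric Lov\'asz local
lemma~\cite[Section~2]{bernshteyn} in the following special case.

\begin{thm}[measurable local lemma]\label{thm:lll}
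Let $X$ be an essentially free standard $G$-space, let $V\subset G$ be finite,
and let $\mathcal B\subset\{1,\dots,m\}^V$ satisfy
\[ \frac{|\mathcal B|}{m^{|V|}}\cdot|V^{-1}V|^8\leq2^{-15}. \]
Then there is a measurable map $u\colon X\longrightarrow\{1,\dots,m\}$ such that
$(u(vx))_{v\in V}\notin\mathcal B$ for almost all~$x\in X$.
\end{thm}

Here the constraint at~$x$ has domain~$Vx$, which meets the domains of at most
$|V^{-1}V|-1$ other constraints.

\begin{prop}[good weights]\label{prop:good}
There is a~$d_0\geq1$, depending only on~$s$, such that for all $d\geq d_0$ and
all essentially free standard $G$-spaces~$X$ there is a measurable
function~$\omega\colon X\longrightarrow[0,d]$ with finitely many values and the
following property: For almost all~$x\in X$, the weights
\[ w_x(v):=\omega(v^{-1}x) \]
are good for every path of length~$d$.
\end{prop}

\begin{proof}
Let $V=V^{-1}$ be the ball of radius~$3d$ around~$1$. We put
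\[ \lambda:=4\log s,\qquad
   q_d:=s^d\cdot\frac{\lambda^d\cdot(d+1)^{(d+1)/2}}{d!}.
\]
By Stirling's formula, $q_d$ decays faster than every exponential function
of~$d$. We choose~$d_0$ such that $4q_d\cdot s^{48d}\leq2^{-15}$ for
all~$d\geq d_0$.

Let $\mathcal B_0\subset[0,d]^V$ be the set of weights that fail to be good for
some path of length~$d$ starting at~$1$. It is closed, because $\Delta^d$ is
compact. There are at most~$s^d$ such paths, so $\mathcal B_0$ has probability at
most~$q_d$ under independent exponential weights of rate~$\lambda$
(Lemma~\ref{lem:ties}). These weights all lie in~$[0,d]$ with probability at
least
\[ 1-|V|\cdot\exp(-\lambda d)\geq1-s^{-d}\geq\tfrac12. \]
Hence, for independent exponential weights conditioned to lie in~$[0,d]$, the
set~$\mathcal B_0$ has probability at most~$2q_d$.

Let $\chi\colon[0,1]\longrightarrow[0,d]$ be the quantile function of this
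conditioned law; it is continuous. If $i$ is uniform in~$\{1,\dots,m\}$, then the
law of~$\chi(i/m)$ converges weakly to the conditioned law as~$m\to\infty$. Since
$\mathcal B_0$ is closed, for large~$m$ the set
\[ \mathcal B:=\bigl\{i\in\{1,\dots,m\}^V\bigm|
   \bigl(\chi(i_{v^{-1}}/m)\bigr)_{v\in V}\in\mathcal B_0\bigr\}
\]
has density at most~$4q_d$. Moreover, $|V^{-1}V|\leq s^{6d}$. So
Theorem~\ref{thm:lll} provides a map~$u$, and we put $\omega:=\chi(u/m)$. Then
almost every~$w_x$ is good for all paths starting at~$1$. Because
$w_{gx}(gv)=w_x(v)$ and $G$ is countable, almost every~$w_x$ is good for all
paths.
\end{proof}

\subsection{From good weights to coboundaries}

\begin{proof}[Proof of Theorem~\ref{thm:paths}]
Let $d\geq d_0$ and $w_x$ be as in Proposition~\ref{prop:good}. After removing an
invariant null set, we may assume that $G$ acts freely on~$X$, that $\omega$ is
Borel, and that all~$w_x$ are good for all paths of length~$d$. For a
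tuple~$\sigma$ of degree~$m$ in~$\Sigma^d$ and a subset~$\kappa\subset\Delta^m$
we write
\[ N_x(\sigma,\kappa):=\bigcup_{t\in\kappa}N_{w_x}(\sigma,t). \]

Let $\sigma$ be a path of length~$d$. Every~$t\in\Delta^d$ has a
neighbourhood~$U$ with $N_x(\sigma,U)=N_{w_x}(\sigma,t)$, since only finitely
many continuous functions compete for the maximum. Up to translation, there are
only finitely many paths of length~$d$ and finitely many relevant configurations
of weights. By the Lebesgue number lemma, there is thus an~$r\in\N$ such that
\begin{equation}\label{eq:small}
 |N_x(\sigma,\kappa)|\leq d
\end{equation}
for all~$x$, all paths~$\sigma$ of length~$d$, and all simplices~$\kappa$ of the
$r$-th barycentric subdivision of~$\Delta^d$.

We choose a Borel injection $\iota\colon X\longrightarrow\R$ and order~$G$ by
declaring $v<_xv'$ if $\iota(v^{-1}x)<\iota(v'^{-1}x)$. This is a total order
because the action is free, and it is equivariant in~$x$. Let
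$\nu_x(\sigma,\kappa)$ be the $<_x$-minimum of~$N_x(\sigma,\kappa)$.

For a tuple~$\sigma$ of degree~$m$ in~$\Sigma^d$, the $(r+1)$-fold barycentric
subdivision operator turns~$\Delta^m$ into a signed sum of affine simplices. The
vertices of each of them are the barycentres of a flag
$\kappa_0\supset\dots\supset\kappa_m$ in the $r$-th subdivision. Replacing each
such simplex by the tuple
\[ \bigl(\nu_x(\sigma,\kappa_0),\dots,\nu_x(\sigma,\kappa_m)\bigr) \]
gives a chain~$R_x(\sigma)\in C_m(G)$. The labels are compatible with faces, so
$R_x\colon\Sigma^d\longrightarrow C_*(G)$ is an augmentation-preserving chain
map. It satisfies $R_{gx}(g\sigma)=gR_x(\sigma)$.

If $m=d$, each of these tuples is weakly increasing for~$<_x$ and, by
\eqref{eq:small}, has at most $d$ different entries. So two consecutive entries
are equal, i.e., $R_x(\sigma)$ is a sum of degenerate tuples.

For $\sigma=(g_0,\dots,g_m)$ we define recursively
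\[ h_x(\sigma):=g_0*\bigl(\sigma-R_x(\sigma)-h_x(\partial\sigma)\bigr), \]
with $h_x:=0$ in negative degrees. Then
$\partial h_x+h_x\partial=\id-R_x$ and $h_{gx}(g\sigma)=gh_x(\sigma)$. For
fixed~$\sigma$, the chain~$R_x(\sigma)$ depends measurably on~$x$ and takes only
finitely many values. By induction, the same is true of~$h_x(\sigma)$.

Every class in~$H^d(G;\Z)$ is represented by an invariant
cocycle~$c\colon C_d(G)\longrightarrow\Z$ that vanishes on degenerate tuples. The
formula $\beta(\sigma)(x):=c(h_x(\sigma))$ defines a $G$-equivariant
$(d-1)$-cochain on~$\Sigma^d$ with values in~$L^\infty(X;\Z)$. For every
path~$\sigma$ of length~$d$ and all~$x$, we obtain
\[ c(\sigma)=c\bigl(R_x(\sigma)\bigr)+c\bigl(\partial h_x(\sigma)\bigr)
   +c\bigl(h_x(\partial\sigma)\bigr)=\beta(\partial\sigma)(x).
\]
Thus the restriction of~$c$ to~$\Sigma^d$ is a coboundary.
\end{proof}

\section{Small cycles in circle bundles}\label{sec:small}

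We return to Setup~\ref{setup}. Classes that live over a skeleton of smaller
dimension can be made small by successive fillings, as in the case of smooth
actions~\cite[Section~6]{fauser}. For a subspace~$P'\subset P$, the
homology~$H_*(P';\alpha)$ is formed with the preimage of~$P'$ in~$\ucov P$.

\begin{prop}\label{prop:small}
Let $\alpha=\Gamma\curvearrowright Y$ be an essentially free standard
$\Gamma$-space and let~$n\geq1$. Then every class in the image of
$H_n(P_{n-1};\alpha)\longrightarrow H_n(P;\alpha)$ has semi-norm zero.
\end{prop}

\begin{proof}
We write $A:=L^\infty(Y;\Z)$ and $A_0:=A^\Lambda$; the latter is a $\Z G$-module.
For a subcomplex~$U\subset\ucov B$, let $\ucov P_U$ be its preimage in~$\ucov P$
and let
\[ K_*(U):=A\otimes_{\Z\Lambda}C_*(\ucov P_U;\Z), \]
with the parametrised $\ell^1$-norm. The formula
$\gamma(f\otimes\sigma):=f\gamma^{-1}\otimes\gamma\sigma$ defines an isometric
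action of~$G$ on~$K_*(\ucov B)$. Its coinvariants are~$C_*(P;\alpha)$, and the
projection does not increase the norm. The ring~$A_0$ acts on~$K_*(U)$ by
multiplication on the first factor, with $|a\cdot x|_1\leq\|a\|_\infty\cdot|x|_1$.
For a $j$-simplex~$\tau$ of~$\ucov B$, a trivialisation of the bundle
identifies~$K_*(\tau)$ with~$C_*(\Delta^j\times S^1;\alpha|_\Lambda)$.

\smallskip
\emph{Step 1: A small transfer.}
Let $\varepsilon>0$. For all simplices~$\tau$ of~$\ucov B$ we construct,
$G$-equivariantly and by induction on~$j=\dim\tau$, chains
$T(\tau)\in K_{j+1}(\tau)$ with
\[ \partial T(\tau)=T(\partial\tau)\quad\text{and}\quad
   |T(\tau)|_1\leq c'_j\cdot\varepsilon,
\]
where $c'_j$ is independent of~$\varepsilon$ and~$\tau$. As $G$ acts freely on
the simplices, it suffices to treat one simplex in each orbit.

For~$j=0$ we take a parametrised fundamental cycle of the fibre of norm at
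most~$\varepsilon$ (Theorem~\ref{thm:ubc}). For~$j\geq1$, the
chain~$T(\partial\tau)$ is a $j$-cycle in~$K_*(\tau)$ of norm at most
$(j+1)\cdot c'_{j-1}\cdot\varepsilon$. It is null-homologous: If $j=1$, it is the
difference of two cycles that represent the class of the fibre, and if $j\geq2$,
we use~\eqref{eq:circle}. The uniform boundary condition
for~$\Delta^j\times S^1$ now provides~$T(\tau)$.

The assignment $a\otimes\tau\longmapsto a\cdot T(\tau)$ is equivariant. It thus
descends to maps
\[ T\colon C_j^{\mathrm{simp}}(B;A_0)\longrightarrow C_{j+1}(P_j;\alpha) \]
that commute with the boundary operators.

\smallskip
\emph{Step 2: The relative class of~$T$.}
By excision and~\eqref{eq:circle}, we have
\begin{equation}\label{eq:page}
\begin{aligned}
 H_{j+1}(P_j,P_{j-1};\alpha)&\cong C_j^{\mathrm{simp}}(B;A_0),\\
 H_i(P_j,P_{j-1};\alpha)&=0\quad\text{for }i\geq j+2,
\end{aligned}
\end{equation}
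and the connecting maps of triples correspond to the simplicial boundary
operator. This is the usual description of the first page of the Serre spectral
sequence, and it holds in the same way for the complexes~$K_*$ over subcomplexes
of~$\ucov B$.

We claim that, for every simplicial chain~$b$, the relative class of~$T(b)$
corresponds to~$b$. It suffices to check that the class of~$T(\tau)$ in
$H_{j+1}(K_*(\tau),K_*(\partial\tau))\cong A_0\otimes\tau$ is~$1\otimes\tau$.
For~$j=0$ this holds by construction. For~$j\geq1$, write the class
as~$a\otimes\tau$. Its image under the connecting map is~$a\otimes\partial\tau$.
This image is also the relative class of~$T(\partial\tau)$, which
is~$1\otimes\partial\tau$ by induction. Hence~$a=1$.

\smallskip
\emph{Step 3: The estimate.}
Let $\zeta\in H_n(P_{n-1};\alpha)$, and let
$b=\sum_{i=1}^l a_i\otimes\tau_i\in C_{n-1}^{\mathrm{simp}}(B;A_0)$ correspond to
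its image in~$H_n(P_{n-1},P_{n-2};\alpha)$. Then $b$ is a cycle, and it does not
depend on~$\varepsilon$. By Step~2, the cycle~$T(b)$ has the same relative class
as~$\zeta$. It follows from~\eqref{eq:page} that $H_n(P_{n-2};\alpha)=0$.
Therefore $T(b)$ represents~$\zeta$. Finally,
\[ |T(b)|_1\leq c'_{n-1}\cdot\varepsilon\cdot\sum_{i=1}^l\|a_i\|_\infty, \]
and $\varepsilon$ was arbitrary.
\end{proof}

\section{Proofs of Theorem~\ref{thm:main} and Theorem~\ref{thm:loc}}
\label{sec:proof}

We keep the notation of Section~\ref{sec:borel}.

\begin{proof}[Proof of Theorem~\ref{thm:loc}]
Let $S$, $D'$, $\varphi$ and~$\theta$ be as in Proposition~\ref{prop:model} and
Corollary~\ref{cor:theta}. We choose~$k$ such that $d:=2k$ is at least the
constant~$d_0$ of Theorem~\ref{thm:paths}. Let $c$ be an invariant cocycle
on~$C_*(G)$ that represents~$e_G^k$ (Lemma~\ref{lem:euler}).

Any two augmentation-preserving chain maps from the free complex~$D'$ to the
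resolution~$C_*(G)$ are homotopic. Hence $c\circ\theta$
represents~$\varphi^*(e^k)$. In degrees at most~$d$, the map~$\theta$ takes
values in~$\Sigma^d$. By Theorem~\ref{thm:paths}, there is an equivariant
cochain~$\beta$ with values in~$L^\infty(X;\Z)$ such that $c=\beta\circ\partial$
on~$\Sigma^d$. So
\[ c\circ\theta=(\beta\circ\theta)\circ\partial' \]
is a coboundary over~$L^\infty(X;\Z)$. As $\varphi$ is a homotopy equivalence,
this proves the first claim.

The shift on~$X=[0,1]^G$ is essentially free, and integration
$L^\infty(X;\Z)\longrightarrow\R$ is a $G$-invariant map that extends the
inclusion of~$\Z$. Therefore $e^k$ vanishes with real coefficients, and thus with
rational coefficients.
\end{proof}

\begin{lem}\label{lem:transfer}
Let $M$ be an oriented closed connected $n$-manifold as in Setup~\ref{setup}, and
let $L$ be~$\Q$ or~$L^\infty(X;\Z)$ for an essentially free standard
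$G$-space~$X$. Then $H_j(B;L)=0$ for all~$j\geq n$, and the transfer
$\tr\colon H_{n-1}(B;L)\longrightarrow H_n(P;L)$ is surjective.
\end{lem}

\begin{proof}
For~$j\geq n$ we have $H_{j+1}(P;L)\cong H_{j+1}(M;L)=0$. By~\eqref{eq:gysin},
the cap product with~$e$ maps~$H_{j+2}(B;L)$ onto~$H_j(B;L)$. So every class
in~$H_j(B;L)$ has the form~$y\cap e^k$, with $k$ as in Theorem~\ref{thm:loc}.
The group~$G$ acts on~$L$ by ring automorphisms, so this cap product depends only
on the image of~$e^k$ in~$H^{2k}(B;L)$, which is zero. This proves the first
claim. The second follows from $H_n(B;L)=0$ and~\eqref{eq:gysin}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $n:=\dim M$ and $L:=L^\infty([0,1]^G;\Z)$. By Lemma~\ref{lem:transfer}, the
image of~$[M]$ in~$H_n(P;L)$ is the transfer of a class in~$H_{n-1}(B;L)$. That
class comes from the $(n-1)$-skeleton of~$B$. By naturality of the transfer, the
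image of~$[M]$ comes from~$H_n(P_{n-1};L)$.

Let $\alpha_0$ be the essentially free $\Gamma$-space from Lemma~\ref{lem:wc}.
The projection to its first factor induces a $\Gamma$-equivariant unital map
\[ L\longrightarrow L^\infty\bigl([0,1]^G\times[0,1]^\Gamma;\Z\bigr). \]
Hence $[M]^{\alpha_0}$, viewed in~$H_n(P;\alpha_0)$, comes
from~$H_n(P_{n-1};\alpha_0)$. Proposition~\ref{prop:small} shows
that~$\ifsv{M}^{\alpha_0}=0$.

If $\alpha$ is any essentially free standard $\Gamma$-space, then
$\alpha_0\prec\alpha$ by Lemma~\ref{lem:wc}, and Theorem~\ref{thm:wc} gives
\[ \|M\|\leq\ifsv{M}\leq\ifsv{M}^\alpha\leq\ifsv{M}^{\alpha_0}=0.\qedhere \]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rational}]
The first claim is part of Lemma~\ref{lem:transfer}. The second follows because
the map from~$M$ to the classifying space of~$G$ factors through~$B$ up to
homotopy.

For the third claim, write $[M]_\Q=\tr(y)$ with~$y\in H_{n-1}(B;\Q)$. By Thom's
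theorem~\cite{thom}, a non-zero multiple of~$y$ is represented by a map
$f\colon N_0\longrightarrow B$ from an oriented closed smooth manifold. The
pullback~$f^*P$ is isomorphic to a smooth principal $S^1$-bundle over~$N_0$. By
naturality of the transfer, $f^*P\longrightarrow P\simeq M$ has non-zero degree
on some component~$N$. The fibres of~$N$ are mapped to~$z$, so they are
$\pi_1$-injective.
\end{proof}

\begin{rem}[the hypotheses]
Injectivity of the orbit cannot be weakened to non-triviality of the action: For
the rotation action on~$S^2$, the Euler class is not nilpotent
and~$\ifsv{S^2}>0$. Compactness of~$M$ enters through the finite complex~$C$ in
Proposition~\ref{prop:model}, which makes the set~$S$ independent of the degree.
That proposition also uses the full coherence of the action. Our argument
therefore says nothing about a single loop of self-equivalences of~$M$ whose
orbit has infinite order.
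\end{rem}

\end{document}
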